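\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\A{\mathcal{A}}
\newcommand\Err{\mathcal{E}}
\newcommand\bt{\mathbf{t}}
\newcommand\eps{\varepsilon}
\newcommand\sa{\mathrm{sa}}
\newcommand\op{\mathrm{op}}
\newcommand\id{\mathrm{id}}
\newcommand\Tr{\mathrm{Tr}}

\begin{document}

\title[Continuity and change of variables for free entropy]{The continuity and change of variables problems for non-microstates free entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
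Voiculescu defined the non-microstates free entropy $\chi^*$ by integrating the free Fisher information along the free heat flow, and asked whether the integrand is continuous and whether $\chi^*$ obeys a change of variables formula. We show that both answers are negative for every number $n \geq 2$ of variables. The formula already fails when a single coordinate is rescaled, and in many variables it fails for a cubic automorphism applied to a semicircular family.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Free Fisher information and free entropy}

The reader is expected to know the basic language of free probability, including free cumulants (see \cite{vdn,ns}). We work in von Neumann algebras with a faithful normal tracial state $\tau$, and write $E_N$ for the conditional expectation onto a von Neumann subalgebra $N$. A \emph{tuple} is a finite list $X=(X_1,\dots,X_n)$ of self-adjoint elements. The letter $S$ is reserved for a standard free semicircular family, free from any tuple to which it is added.

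In \cite{voi5}, Voiculescu attached to a tuple $X$ its conjugate variables, or \emph{free scores}. These are the elements $J_j(X) \in L^2(W^*(X))$, unique when they exist, such that
\[ \tau( J_j(X) P(X) ) = (\tau \otimes \tau)( (\partial_j P)(X) ) \]
for all noncommutative polynomials $P$, where $\partial_j$ is the derivation with $\partial_j x_l = \delta_{jl}\, 1 \otimes 1$. The \emph{free Fisher information} is $\Phi^*(X) \coloneqq \sum_j \|J_j(X)\|_2^2$, or $+\infty$ if some score does not exist, and the \emph{non-microstates free entropy} is
\begin{equation}\label{chi-def}
 \chi^*(X) \coloneqq \frac12 \int_0^\infty \left( \frac{n}{1+t} - \Phi^*(X + \sqrt t S) \right) dt + \frac n2 \log 2\pi e.
\end{equation}
When $\Phi^*(X)<\infty$ the entropy is finite, and substitutions in the integral give
\begin{align}
 \chi^*(X+S) - \chi^*(X) &= \frac12 \int_0^1 \Phi^*(X+\sqrt t S)\,dt, \label{debruijn}\\
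 \chi^*(\lambda X) &= \chi^*(X) + n \log \lambda \qquad (\lambda>0). \label{dilate}
\end{align}

\begin{example}
A standard semicircular family has $J_j(S)=S_j$. The integrand in \eqref{chi-def} then vanishes, so $\chi^*(S) = \frac n2 \log 2\pi e$.
\end{example}

Voiculescu had earlier defined the \emph{microstates free entropy} $\chi$ through volumes of matrix approximations \cite{voi2}. The two entropies agree for $n=1$ \cite{voi5}, and for the laws associated with suitable convex potentials \cite{dab-laplace,jekel-convex}. Biane, Capitaine and Guionnet \cite{bcg} showed that $\chi \leq \chi^*$ always. A tuple with $-\infty<\chi<\chi^*$ was recently constructed by OpenAI \cite{openai}. That example needs a large number of variables, about $5 \times 10^{15}$ in the version worked out by Jekel \cite{jekel}.

\subsection{Two problems of Voiculescu}

Two basic questions about $\chi^*$ itself were left open in \cite{voi5}; see the survey \cite[\S 3]{voi-survey}.

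The \emph{continuity problem} asks whether $t \mapsto \Phi^*(X+\sqrt t S)$ is continuous. This function is non-increasing and right continuous \cite{voi5}. For $n=1$ it is continuous on $(0,\infty)$, by the regularity theory of Biane \cite{biane}. For several variables, Dabrowski \cite{dab-reversal} obtained regularity of the scores at almost every time. Our first result is that exceptional times do occur.

\begin{theorem}[Discontinuity of free Fisher information]\label{jump}
For every $n \geq 2$ there is an $n$-tuple $X$ with $\Phi^*(X)<\infty$ such that $t \mapsto \Phi^*(X+\sqrt t S)$ has a jump at some $t>0$.
\end{theorem}

The \emph{change of variables problem} asks whether
\begin{equation}\label{cov}
 \chi^*(F(X)) = \chi^*(X) + (\Tr \otimes \tau \otimes \tau^{\op}) \log |DF(X)|
\end{equation}
for invertible transformations $F$ given by noncommutative power series, where $DF = (\partial_l F_j)_{j,l}$. The corresponding formula for $\chi$ is proved in \cite[\S 3]{voi2}. For $\chi^*$ it holds for translations, dilations and orthogonal maps, and whenever $\chi=\chi^*$ at both $X$ and $F(X)$. It fails, however, for a polynomial automorphism applied to a semicircular family.

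\begin{theorem}[Failure for a cubic automorphism]\label{cubic}
There is $c>0$ such that the following holds for all sufficiently large $m$. There is a list $C$ of $m^3$ self-adjoint homogeneous cubic polynomials in $m$ variables such that the map $F(x,x') \coloneqq (x, x'+C(x))$ in $m+m^3$ variables satisfies
\[ \chi^*(F(S)) \geq \chi^*(S) + c\, m^{3/2}. \]
\end{theorem}

Here $F$ has a polynomial inverse and $DF$ is unipotent, so the last term of \eqref{cov} is zero. Since $\chi(F(S))=\chi(S)=\chi^*(S)$, the two entropies can differ even on polynomial generators of a free group factor. Nor can \eqref{cov} be saved by restricting to linear maps or to few variables.

\begin{theorem}[Failure for linear maps]\label{linear}
For every $n \geq 2$ there are an $n$-tuple $X$ with $\Phi^*(X)<\infty$ and a number $\lambda>0$ such that
\[ \chi^*(X_1,\dots,X_{n-1},\lambda X_n) \neq \chi^*(X) + \log \lambda. \]
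\end{theorem}

\begin{corollary}[Consequences for pairs]\label{cor}
Each of the following holds for some pair $(X_1,X_2)$ of finite free Fisher information.
\begin{itemize}
\item[(i)] $\chi^*(X_1,X_2) \neq \chi^*(X_1 : W^*(X_2)) + \chi^*(X_2)$, where the relative entropy is that of \cite{voi5}.
\item[(ii)] $\chi^*(X_1)+\chi^*(X_2)-\chi^*(X_1,X_2) \neq i^*(W^*(X_1),W^*(X_2))$, where $i^*$ is the mutual free information of \cite{voi6}.
\item[(iii)] $-\infty < \chi(X_1,X_2) < \chi^*(X_1,X_2)$.
\end{itemize}
\end{corollary}

To our knowledge both problems were open; the separation of $\chi$ from $\chi^*$ does not by itself decide either of them. Part (iii) reduces the number of variables in that separation to the least possible.

Parts of our proofs resemble the argument by which Shlyakhtenko and Tao \cite{st} proved that $\Phi^*$ decreases along fractional free convolution powers. They express the score of a minor $pXp$ as a conditional expectation of the minor of the score, apply Pythagoras' theorem, and integrate along the heat flow. A fourth moment computation then tells them when the conditioning loses nothing. Similar operations appear here, but we need to know how much the conditioning loses. In Section \ref{score-sec} we show that almost everything about $X$ is lost once the noise level $t$ is much larger than $\|\sum_j X_j \otimes X_j^{\op}\|$. This leads to Theorem \ref{cubic} in Section \ref{cubic-sec}. In Section \ref{jump-sec} a fourth moment computation shows that, for tuples built from a property (T) group, the loss cannot take certain intermediate values, so it has to jump. In Section \ref{minor-sec} we also relate scores to minors. We build a pair whose minors form a prescribed long tuple, and read off its scores from their minors. This gives Theorems \ref{jump} and \ref{linear}.

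The estimate in Section \ref{score-sec} rests on a cumulant expansion from \cite{openai,jekel}, which we reprove in Appendix \ref{app}. The examples are modelled on tensor principal component analysis, where estimators of bounded degree fail well before the information runs out, and where the error of message passing algorithms jumps \cite{mr,lmlkz}.

\section{Scores and conditional expectations}\label{score-sec}

We need two tools. The first converts Fisher information into a distance to a subalgebra.

\begin{lemma}[Scores under semicircular noise]\label{stein}
Let $X$ be a tuple, let $t_1,\dots,t_n>0$, and put $Y_j \coloneqq X_j + \sqrt{t_j} S_j$ and $N \coloneqq W^*(Y)$.
\begin{itemize}
\item[(i)] We have $J_j(Y) = t_j^{-1/2} E_N S_j$, and
\begin{equation}\label{mmse}
 \|J_j(Y)\|_2^2 = \frac{1}{t_j} - \frac{\|X_j - E_N X_j\|_2^2}{t_j^2}.
\end{equation}
\item[(ii)] If $J_j(X)$ exists, then $J_j(Y) = E_N J_j(X)$.
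\item[(iii)] We have $\sum_j [Y_j, J_j(Y)] = 0$.
\end{itemize}
\end{lemma}

\begin{proof}
These facts are from \cite{voi5,voi6}. Adjoining free variables does not change a score \cite[Proposition 3.6]{voi5}. So within the tuple $(X,S)$ the score of $S_j$ is $S_j$, and that of $X_j$ is $J_j(X)$ if the latter exists. Testing against $P(Y)$ gives both formulae for $J_j(Y)$. Then \eqref{mmse} follows from Pythagoras' theorem, because $\sqrt{t_j}(S_j - E_N S_j) = -(X_j - E_N X_j)$.

For (iii), let $P = Y_{j_1} \cdots Y_{j_d}$ and $b_l \coloneqq \tau(Y_{j_1} \cdots Y_{j_l})\, \tau(Y_{j_{l+1}} \cdots Y_{j_d})$. The definition of the score gives $\sum_j \tau(J_j(Y) [P,Y_j]) = \sum_{l=1}^d (b_{l-1} - b_l) = 0$.
\end{proof}

The second tool bounds conditional expectations by free cumulants $\kappa$. It comes from the expansion in higher order conjugate variables used in \cite{openai} and \cite[\S 3]{jekel}. A classical counterpart is the low degree bound of Schramm and Wein \cite{sw}.

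\begin{proposition}[Cumulant bound]\label{cumulant}
Let $X$ be a tuple in an algebra $Q$ which is free from $S$, and let $N \coloneqq W^*(X+S)$. Then for $z \in Q$,
\[ \|E_N z\|_2^2 \leq \sum_{d \geq 0}\ \sum_{w \in \{1,\dots,n\}^d} |\kappa(z, X_{w_1},\dots,X_{w_d})|^2. \]
\end{proposition}

\begin{proof} See Appendix \ref{app}. \end{proof}

The right-hand side can be controlled by a single norm. For a tuple $X$ in $Q$ define
\[ K_X \coloneqq \sum_j X_j \otimes X_j^{\op} \in Q \mathbin{\bar\otimes} Q^{\op}, \qquad \rho(X) \coloneqq \|K_X\|. \]

\begin{proposition}[Loss of information]\label{loss}
Let $X$ be a tuple in an algebra $Q$ which is free from $S$, and let $N$ be generated by the elements $X_j + \sqrt{t_j} S_j$, where $t_j>0$. Then for $z \in Q$,
\[ \|E_N z - \tau(z)\|_2^2 \leq 512\, \Big\| \sum_j t_j^{-1} X_j \otimes X_j^{\op} \Big\|\, \|z\|_2^2. \]
\end{proposition}

\begin{proof}
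After rescaling the $X_j$ and centering $z$, we may assume that all $t_j=1$ and $\tau(z)=0$. Write $\rho = \rho(X)$ and $X_w = X_{w_1} \cdots X_{w_d}$. For any $y \in Q$,
\begin{equation}\label{moments}
 \sum_{|w|=d} |\tau(y X_w)|^2 = (\tau \otimes \tau^{\op})\big( (y \otimes (y^*)^{\op}) K_X^d \big) \leq \|y\|_2^2\, \rho^d.
\end{equation}
Expand $\kappa(z,X_{w_1},\dots,X_{w_d})$ by M\"obius inversion over the noncrossing partitions of $d+1$ points. There are at most $4^d$ partitions, and the M\"obius coefficients are at most $4^d$ in size. As a function of $w$, the product of moments attached to a partition is a tensor product over its blocks. We apply \eqref{moments} with $y=z$ to the block containing $z$, and with $y=1$ to the other blocks. This shows that the function has $\ell^2$ norm at most $\|z\|_2\, \rho^{d/2}$. Proposition \ref{cumulant} now gives
\[ \|E_N z\|_2^2 \leq \|z\|_2^2 \sum_{d \geq 1} (256 \rho)^d. \]
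This proves the claim when $512\rho \leq 1$, and otherwise the claim is trivial.
\end{proof}

In a nonamenable algebra, $\rho(X)$ can be far smaller than $\sum_j \|X_j\|_2^2$, and all of our examples exploit this. To keep them self-adjoint we use the following device. Let $(z_\alpha)$ be a finite family, with an involution $\alpha \mapsto \alpha^*$ of the index set such that $z_{\alpha^*} = z_\alpha^*$. The elements $z_\alpha^{\sa} \coloneqq \frac{1+i}{2} z_\alpha + \frac{1-i}{2} z_\alpha^*$ are self-adjoint, and expanding shows that
\begin{equation}\label{herm}
 \sum_\alpha z_\alpha^{\sa} \otimes z_\alpha^{\sa} = \sum_\alpha z_\alpha \otimes z_\alpha^*
\end{equation}
in the algebraic tensor product.

\section{A cubic change of variables}\label{cubic-sec}

This section establishes Theorem \ref{cubic}. For $\alpha = (a,b,c) \in \{1,\dots,m\}^3$ define
\[ C_\alpha(x) \coloneqq m^{-1/2} (x_a x_b x_c)^{\sa}. \]
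Let $s=(s_1,\dots,s_m)$ be a standard semicircular family, and abbreviate $C_\alpha = C_\alpha(s)$. Then $\tau(C_\alpha)=0$ and $\|C_\alpha\| \leq 12 m^{-1/2}$. Since $\|s_a s_b s_c\|_2 \geq 1$, \eqref{herm} gives
\begin{equation}\label{variance}
 m^2 \leq \sum_\alpha \|C_\alpha\|_2^2 \leq 144\, m^2.
\end{equation}
On the full Fock space $s_a = \ell_a + \ell_a^*$, where the $\ell_a$ are isometries with orthogonal ranges. Hence $\rho(s) \leq 2 \|\sum_a s_a^2\|^{1/2}$. Also $K_C = m^{-1} K_s^3$ by \eqref{herm}. Thus $\rho(s) \leq 4\sqrt m$ and $\rho(C) \leq 64 \sqrt m$, so that
\begin{equation}\label{threshold}
 512 \left( \frac{\rho(s)}{t_1} + \frac{\rho(C)}{t_2} \right) \leq \frac12 \qquad \text{whenever } t_1,t_2 \geq t_* \coloneqq 10^5 \sqrt m.
\end{equation}

Extend $s$ to a standard semicircular family $(s,s')$ with $s' = (s'_\alpha)$, and let
\[ X \coloneqq F(s,s') = (s, s'+C). \]
Write $J_a(t)$ and $J_\alpha(t)$ for the two kinds of scores of $X+\sqrt t S$, and $N_t$ for the algebra this tuple generates. By \eqref{chi-def}, $2(\chi^*(X) - \chi^*(s,s'))$ is equal to
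\begin{equation}\label{split}
 \sum_\alpha \int_0^\infty \left( \frac1{1+t} - \|J_\alpha(t)\|_2^2 \right) dt + \sum_a \int_0^\infty \left( \frac1{1+t} - \|J_a(t)\|_2^2 \right) dt.
\end{equation}

For the first sum we count $s'$ as part of the noise. Then $X+\sqrt t S$ is the tuple $(s,C)$ with free semicircular noise of variance $t$ added to $s$ and of variance $1+t$ added to $C$. By \eqref{mmse}, the first sum is
\[ \int_0^\infty \sum_\alpha \|C_\alpha - E_{N_t} C_\alpha\|_2^2\, \frac{dt}{(1+t)^2}. \]
For $t \geq t_*$, Proposition \ref{loss} and \eqref{threshold} give $\|E_{N_t} C_\alpha\|_2^2 \leq \frac12 \|C_\alpha\|_2^2$. By \eqref{variance}, the first sum is therefore at least $m^2/(2+2t_*)$.

For the second sum a crude bound on $J_a(X)$ will do. Given a polynomial $P$, put $R \coloneqq P \circ F$. The chain rule reads
\[ \partial_a R = (\partial_a P) \circ F + \sum_\alpha (\partial_\alpha R) \# (\partial_a C_\alpha), \]
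where $(p \otimes q) \# (u \otimes v) \coloneqq pu \otimes vq$. If $u,v$ are polynomials in $s$ alone, then on evaluating at $(s,s')$ we have
\[ (\tau \otimes \tau)( (\partial_\alpha R) \# (u \otimes v) ) = (\tau \otimes \tau)( \partial_\alpha (uRv) ) = \tau( v s'_\alpha u R). \]
Hence $J_a(X) = s_a - \sum_\alpha \sum v s'_\alpha u$, where the inner sum is over the terms $u \otimes v$ of $\partial_a C_\alpha$. There are $O(m^3)$ terms in all, each of norm $O(1)$, so $\|J_a(X)\|_2^2 \leq L$ for some $L = O(m^6)$. Parts (i) and (ii) of Lemma \ref{stein} now give $\|J_a(t)\|_2^2 \leq \min(L,1/t)$. Since
\[ \int_0^\infty \left( \frac1{1+t} - \min(L,1/t) \right) dt = -1-\log L, \]
the quantity \eqref{split} is at least
\[ \frac{m^2}{2+2t_*} - m(1+\log L). \]
The first term has order $m^{3/2}$ and the second is $O(m \log m)$. Theorem \ref{cubic} follows.

\section{Proof of discontinuity}\label{jump-sec}

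Here we produce a jump using many variables, with enough room in the estimates to pass to two variables afterwards.

Let $\Gamma$ be an infinite group with Kazhdan's property (T) and infinite nontrivial conjugacy classes, for instance $\mathrm{SL}_3(\mathbb{Z})$ (see \cite{bhv}). Its von Neumann algebra $Q$ is a factor, generated by unitaries $u_g$. Fix
\[ \eps \coloneqq 10^{-9}. \]
By property (T), a high convolution power $\mu$ of the lazy simple random walk on $\Gamma$ satisfies $\|\sum_g \mu(g) \pi(g)\| \leq \eps$ for every unitary representation $\pi$ without nonzero invariant vectors. The measure $\mu$ is symmetric and finitely supported. Let $X=(X_1,\dots,X_n)$ list the elements $(\mu(g)^{1/2} u_g)^{\sa}$ for $g$ in its support.

By \eqref{herm} we have $\sum_j X_j^2 = 1$. On any Hilbert $Q$-bimodule, the self-adjoint operator
\[ T\zeta \coloneqq \sum_j X_j \zeta X_j = \sum_g \mu(g)\, u_g \zeta u_g^* \]
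fixes the $Q$-central vectors. If $P$ is the projection onto these vectors, then
\begin{equation}\label{kazhdan}
 \|T-P\| \leq \eps, \qquad T^2 \geq P.
\end{equation}
The coarse bimodule $L^2(Q) \otimes L^2(Q)$ has no nonzero central vectors, since $\Gamma$ is infinite. Hence
\begin{equation}\label{rho-small}
 \sum_j \tau(X_j)^2 \leq \rho(X) \leq \eps.
\end{equation}

Let $\A \coloneqq Q * W^*(S_1,\dots,S_r)$ for some $r \geq n$.

\begin{lemma}[Free noise]\label{fock}
The $Q$-central vectors of $L^2(\A)$ are the scalars, and $\|\sum_{j=1}^n X_j \zeta S_j\|_2 \leq 2\|\zeta\|_2$ for all $\zeta \in L^2(\A)$.
\end{lemma}

\begin{proof}
We use the Fock space model \cite{shl}
\[ L^2(\A) = \bigoplus_{d \geq 0} L^2(Q) \otimes (\C^r \otimes L^2(Q))^{\otimes d}, \]
in which $Q$ acts on the two outer factors. The summands with $d \geq 1$ are multiples of the coarse bimodule, and $Q$ is a factor, which gives the first claim. Right multiplication by $S_j$ is $R_j + R_j^*$, where $R_j \zeta \coloneqq \zeta \otimes e_j \otimes 1$. The $R_j$ are isometries with orthogonal ranges, and they commute with the left action of $Q$. So $\sum_j X_j R_j$ is an isometry, and the operator in the second claim is this isometry plus its adjoint.
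\end{proof}

For a von Neumann subalgebra $N \subset \A$, we measure how much of $X$ survives conditioning by
\[ \theta(N) \coloneqq \sum_j \|E_N X_j\|_2^2 = 1 - \sum_j \|X_j - E_N X_j\|_2^2. \]
The next proposition is the heart of the argument. If $N$ contains a noisy copy of $X$, then $\theta(N)$ essentially avoids the interval $(\frac12,1)$. This is an approximate form of the gap between the values $1$ and $2$ of the Jones index \cite{jones}. The averaging of the Jones projection in the proof goes back to Christensen \cite{chr}.

\begin{proposition}[Forbidden interval]\label{gap}
Let $\eta > 0$. Suppose that $N$ contains elements $Y_j = X_j + G_j$ such that $\|\sum_j X_j \zeta G_j\|_2 \leq \eta \|\zeta\|_2$ for all $\zeta \in L^2(\A)$. Then $\theta = \theta(N)$ satisfies
\[ (1-\theta)(2\theta-1) \leq \eps + 48(\eps+\eta)^2. \]
\end{proposition}

\begin{proof}
Let $e$ be the projection of $L^2(\A)$ onto $L^2(N)$. The basic construction $\langle \A,e \rangle$ is the commutant of the right action of $N$. It carries a semifinite trace with $\Tr(aeb) = \tau(ab)$ for $a,b \in \A$, and every $z \in \langle \A,e \rangle$ obeys
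\begin{equation}\label{eval}
 \|z(1)\|_2^2 = \Tr(e z^* z e) \leq \Tr(z^* z).
\end{equation}
In the $Q$-bimodule $L^2(\langle \A,e \rangle, \Tr)$ the vector $e$ has norm one, and
\[ \langle Te,e \rangle = \theta, \qquad \langle T^2 e,e \rangle = \sum_{j,l} \|E_N(X_j X_l)\|_2^2. \]
So \eqref{kazhdan} gives
\begin{equation}\label{lower}
 \sum_{j,l} \|E_N(X_j X_l)\|_2^2 \geq \theta - \eps.
\end{equation}
We will bound the same sum from above. Put
\[ Z_j \coloneqq E_N X_j, \qquad h_j \coloneqq X_j - Z_j, \qquad v \coloneqq \sum_j X_j Z_j. \]

We first show that $v$ is nearly a scalar. The vector $\xi \coloneqq Pe$ is the $L^2$ limit of the positive contractions $T^l e$. It is therefore a positive contraction in $\langle \A,e \rangle$, commuting with the left action of $Q$ and the right action of $N$. Let $w \coloneqq \xi(1) \in L^2(\A)$, so that $\|w\|_2 \leq 1$. As $v = (Te)(1)$, we get $\|v-w\|_2 \leq \eps$ from \eqref{kazhdan} and \eqref{eval}. Since $Y_j \in N$, we have $X_j w Y_j = \xi(X_j Y_j)$, and summing in $j$ gives
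\[ Tw + \sum_j X_j w G_j = w + \xi\Big( \sum_j X_j G_j \Big). \]
Thus $\|Tw-w\|_2 \leq 2\eta$. By \eqref{kazhdan} and Lemma \ref{fock}, $Tw$ is within $\eps$ of a scalar. Since $\tau(v)=\theta$, we arrive at
\begin{equation}\label{scalar}
 \|v-\theta\|_2 \leq \delta \coloneqq 2(\eps+\eta).
\end{equation}

Next, observe that
\[ \sum_j Z_j^2 = E_N v, \quad \sum_j h_j Z_j = v - E_N v, \quad \sum_j h_j^2 = 1 - v - v^* + E_N v. \]
These elements have traces $\theta$, $0$ and $1-\theta$. By \eqref{scalar}, their $L^2$ distances to the scalars are at most $\delta$, $\delta$ and $3\delta$. Now $E_N(X_j X_l) = Z_j Z_l + E_N(h_j h_l)$, so by traciality
\begin{align*}
 \sum_{j,l} \|E_N(X_j X_l)\|_2^2
 &\leq \sum_{j,l} \Big( \|Z_j Z_l\|_2^2 + 2 \operatorname{Re} \tau(Z_l Z_j h_j h_l) + \|h_j h_l\|_2^2 \Big) \\
 &= \Big\| \sum_j Z_j^2 \Big\|_2^2 + 2 \Big\| \sum_j h_j Z_j \Big\|_2^2 + \Big\| \sum_j h_j^2 \Big\|_2^2 \\
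 &\leq \theta^2 + (1-\theta)^2 + 12\delta^2.
\end{align*}
Comparing this with \eqref{lower} proves the proposition, because $\theta - \theta^2 - (1-\theta)^2 = (1-\theta)(2\theta-1)$.
\end{proof}

Set $t_+ \coloneqq 10^{-5}$ and $t_- \coloneqq t_+/n$.

\begin{corollary}\label{three}
Let $t \in [t_-,t_+]$, and suppose that each $X_j + \sqrt t S_j$ is within $10^{-3}/n$ of an element of $N$ in operator norm.
\begin{itemize}
\item[(i)] We have $\theta(N) \notin [0.6,0.9]$.
\item[(ii)] If $t=t_-$, then $\theta(N)>0.9$.
\item[(iii)] If $t=t_+$ and $\|E_N z - \tau(z)\|_2^2 \leq 512\, t^{-1} \rho(X) \|z\|_2^2$ for all $z \in Q$, then $\theta(N)<0.6$.
\end{itemize}
\end{corollary}

\begin{proof}
By Lemma \ref{fock} and $\|X_j\| \leq 1$, Proposition \ref{gap} applies with $\eta = 2\sqrt t + 10^{-3} < 10^{-2}$. It gives $(1-\theta)(2\theta-1) < 0.01$, whereas this product is at least $0.08$ on $[0.6,0.9]$. This proves (i). In case (ii) we have $1-\theta \leq n(\sqrt{t_-} + 10^{-3}/n)^2 < 0.1$. In case (iii), \eqref{rho-small} gives $\theta \leq \eps + 512\eps/t_+ < 0.1$.
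\end{proof}

Apply this to $N_t \coloneqq W^*(X+\sqrt t S)$, for which Proposition \ref{loss} supplies the hypothesis of (iii). The function $\theta(N_t)$ starts above $0.9$ at $t_-$, ends below $0.6$ at $t_+$, and takes no value in between. By \eqref{mmse},
\[ \Phi^*(X+\sqrt t S) = \frac nt - \frac{1-\theta(N_t)}{t^2}. \]
So the free Fisher information is discontinuous on $[t_-,t_+]$.

\section{Reduction to two variables via minors}\label{minor-sec}

We now store two long tuples as the minors of a single pair of operators. If one may condition on a matrix algebra, then the Fisher information of a matrix is determined by that of its entries, as in the work of Nica, Shlyakhtenko and Speicher \cite{nss}. We remove the conditioning by adding two large scalar matrices, from which a copy of the matrix algebra can be recovered in spite of the noise.

\begin{proposition}[Scores of a pair from its minors]\label{pack}
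Let $k \geq 2$, and let $x^1,x^2$ be $k$-tuples in a tracial von Neumann algebra $Q$. Let $\A$ be the free product of $Q$ with the algebra of a standard semicircular family of size $2k^2$, and label $2k$ members of this family as $S^j_a$, where $j=1,2$ and $1 \leq a \leq k$. Then there are a smooth function $\psi \colon (0,\infty)^2 \to \R$ and pairs $V$ in $M_k(\C) \otimes Q$, depending on a large parameter $\Lambda$, with the following property.

Let $\bt=(t_1,t_2)$ range over a compact subset of $(0,\infty)^2$, and put
\[ Y(\bt) \coloneqq (V_1 + \sqrt{t_1} S_1, V_2 + \sqrt{t_2} S_2). \]
For $\Lambda$ large enough there are von Neumann subalgebras $N_\bt \subset \A$ such that:
\begin{itemize}
\item[(i)] Each $x^j_a + \sqrt{t_j} S^j_a$ is within $O(1/\Lambda)$ of $N_\bt$ in operator norm.
\item[(ii)] For $z \in Q$,
\[ \|E_{N_\bt} z - \tau(z)\|_2^2 \leq 512 \left( \frac{\rho(x^1)}{t_1} + \frac{\rho(x^2)}{t_2} \right) \|z\|_2^2. \]
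\item[(iii)] With $\Err_j(\bt) \coloneqq \sum_a \|x^j_a - E_{N_\bt} x^j_a\|_2^2$,
\[ k^2 \|J_j(Y(\bt))\|_2^2 = \frac{\partial \psi}{\partial t_j}(\bt) - \frac{\Err_j(\bt)}{t_j^2} + O(1/\Lambda). \]
\end{itemize}
The implied constants depend only on $k$, $x^1$, $x^2$ and the compact set.
\end{proposition}

\begin{proof}
All errors $O(1/\Lambda)$ involving operators are in operator norm.

\emph{The pair.} Let $H = H_1 \oplus H_2$, where each $H_j$ is the real Hilbert space $M_k(\C)_{\sa}$ with inner product $\Tr(\beta\beta')$. For a pair $U$ of elements of $M_k(\C) \otimes \A$ and $\beta=(\beta_1,\beta_2) \in H$, define
\[ U(\beta) \coloneqq k^{1/2} \sum_{j=1}^2 (\Tr \otimes \id)(\beta_j U_j) \in \A. \]
If $\beta$ runs over an orthonormal basis of $H_j$, then
\begin{equation}\label{parseval}
 U_j = k^{-1/2} \sum_\beta \beta \otimes U(\beta), \qquad k^2 \|U_j\|_2^2 = \sum_\beta \|U(\beta)\|_2^2.
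\end{equation}
When $\beta = p \in H_j$ is a rank one projection, $U(p)$ is the normalized minor $k^{1/2} p U_j p$ of \cite{st}, viewed as an element of $\A$.

Let $p^1_1,\dots,p^1_k \in H_1$ be the projections onto the standard basis vectors of $\C^k$. Let $p^2_1,\dots,p^2_k \in H_2$ be the projections onto the vectors of an orthonormal basis beginning with $k^{-1/2}(1,\dots,1)$. Extend these $2k$ elements to orthonormal bases of $H_1$ and $H_2$. Index the semicircular generators of $\A$ by these bases as $S(\beta)$, with $S(p^j_a)=S^j_a$, and define $S_1,S_2$ by \eqref{parseval}. Since $\sum_\beta \beta b \beta = \Tr(b)$ for $b \in M_k(\C)$, they form an $(M_k(\C) \otimes Q)$-valued semicircular family with covariance $b \mapsto \delta_{jl} \tau(b)$. That is, they are standard free semicirculars, free from $M_k(\C) \otimes Q$ (see \cite{shl}). We set
\[ D_j \coloneqq \sum_a a\, p^j_a, \qquad B_j \coloneqq k^{-1/2} \sum_a p^j_a \otimes x^j_a, \qquad V \coloneqq \Lambda D + B. \]
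Thus $Y = Y(\bt) = \Lambda D + G$, where $G_j \coloneqq B_j + \sqrt{t_j} S_j$ is $O(1)$.

Decompose $H$ orthogonally as $H_{\mathrm{d}} \oplus H_{\mathrm{c}} \oplus H_{\mathrm{r}}$. Here $H_{\mathrm{d}}$ is spanned by the $p^j_a$, the space $H_{\mathrm{c}}$ consists of the commutators $(i[c,D_1], i[c,D_2])$ with $c \in M_k(\C)_{\sa}$, and $H_{\mathrm{r}}$ is what remains. Let $\Sigma$ act on $H_j$ as multiplication by $\sqrt{t_j}$. Then
\begin{equation}\label{G-entries}
 G(p^j_a) = x^j_a + \sqrt{t_j} S^j_a, \qquad G(\beta) = S(\Sigma\beta) \quad \text{for } \beta \perp H_{\mathrm{d}}.
\end{equation}

\emph{Recovering the matrix algebra.} Let $M \coloneqq W^*(Y)$, and let $e_{ab}$ be the standard matrix units, so that $e_{a1} = k\, p^1_a p^2_1 p^1_1$. Since $Y_j/\Lambda = D_j + O(1/\Lambda)$, the spectral projection $q^j_a \in M$ of $Y_j/\Lambda$ for $[a-\frac13,a+\frac13]$ equals $p^j_a + O(1/\Lambda)$, and $\sum_a q^j_a = 1$. The polar part $f_a \in M$ of $k\, q^1_a q^2_1 q^1_1$ is then a partial isometry from $q^1_1$ onto $q^1_a$, with $f_a = e_{a1} + O(1/\Lambda)$. The element $g \coloneqq \sum_a f_a e_{1a} = 1+O(1/\Lambda)$ satisfies $g e_{ab} = f_a f_b^* g$. So its polar part is a unitary $u = 1+O(1/\Lambda)$ with $u e_{ab} u^* = f_a f_b^* \in M$. Hence
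\[ u^* M u = M_k(\C) \otimes N_\bt \]
for a von Neumann subalgebra $N_\bt \subset \A$.

Both $M$ and $u$ lie in the algebra generated by $M_k(\C)$ and $G$. Therefore $N_\bt \subset W^*(G(\beta) : \beta \in H)$. In view of \eqref{G-entries}, claim (ii) follows from Proposition \ref{loss}, applied to $(x^1,x^2)$ padded with zeros.

Write $u = e^{ih}$ with $h=h^*=O(1/\Lambda)$. The element
\[ u^* Y_j u - \Lambda D_j = G_j - i\Lambda [h,D_j] + O(1/\Lambda) \]
belongs to $M_k(\C) \otimes N_\bt$. If $\beta \perp H_{\mathrm{c}}$ then $\sum_j [D_j,\beta_j]=0$, so pairing with $\beta$ removes the commutator term. Consequently
\begin{equation}\label{near}
 G(\beta) \in N_\bt + O(\|\beta\|/\Lambda) \qquad \text{for } \beta \in H_{\mathrm{d}} \oplus H_{\mathrm{r}}.
\end{equation}
This includes claim (i).

\emph{The minors of the score.} Let $J = (J_1(Y),J_2(Y))$. By Lemma \ref{stein}(i) and $u = 1+O(1/\Lambda)$, we have $\sqrt{t_j} J_j = (\id \otimes E_{N_\bt}) S_j + O(1/\Lambda)$. In other words,
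\begin{equation}\label{score-minor}
 J(\Sigma\beta) = E_{N_\bt} S(\beta) + O(\|\beta\|/\Lambda) \qquad \text{for } \beta \in H.
\end{equation}
The operator $\Sigma$ is self-adjoint and preserves $H_{\mathrm{d}}$. So we have a second orthogonal decomposition
\[ H = H_{\mathrm{d}} \oplus \Sigma^{-1} H_{\mathrm{c}} \oplus \Sigma H_{\mathrm{r}}, \]
and we evaluate $E_{N_\bt} S(\beta)$ on each piece.

On $H_{\mathrm{d}}$, claim (i) and Pythagoras' theorem give
\[ \|E_{N_\bt} S^j_a\|_2^2 = 1 - t_j^{-1} \|x^j_a - E_{N_\bt} x^j_a\|_2^2 + O(1/\Lambda). \]
By Lemma \ref{stein}(iii), $\Lambda \sum_j [D_j,J_j] = -\sum_j [G_j,J_j] = O(1)$. Hence $J(\gamma) = O(\|\gamma\|/\Lambda)$ for $\gamma \in H_{\mathrm{c}}$, and \eqref{score-minor} gives $E_{N_\bt} S(\beta) = O(\|\beta\|/\Lambda)$ on $\Sigma^{-1} H_{\mathrm{c}}$. On $\Sigma H_{\mathrm{r}}$, \eqref{G-entries} and \eqref{near} give $E_{N_\bt} S(\beta) = S(\beta) + O(\|\beta\|/\Lambda)$.

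Let $\Pi$ and $P_j$ be the orthogonal projections onto $\Sigma H_{\mathrm{r}}$ and $H_j$. Combining the three cases with \eqref{parseval} and \eqref{score-minor}, we obtain
\[ k^2 t_j \|J_j\|_2^2 = k - \frac{\Err_j(\bt)}{t_j} + \Tr(P_j \Pi) + O(1/\Lambda). \]
If $\iota \colon H_{\mathrm{r}} \to H$ is the inclusion, then $\Pi = \Sigma \iota (\iota^* \Sigma^2 \iota)^{-1} \iota^* \Sigma$. Since $\Sigma^2 = t_1 P_1 + t_2 P_2$, it follows that $\Tr(P_j \Pi) = t_j\, \partial_{t_j} \log\det(\iota^* \Sigma^2 \iota)$. So (iii) holds with
\[ \psi(\bt) \coloneqq k \log(t_1 t_2) + \log\det(\iota^* \Sigma^2 \iota). \qedhere \]
\end{proof}

Both $\Phi^*$ and $\chi^*$ are additive over free tuples \cite{voi5}. By adjoining free semicirculars, it is therefore enough to prove Theorems \ref{jump} and \ref{linear} for pairs.

\begin{proof}[Proof of Theorem \ref{jump}]
Apply Proposition \ref{pack} with $x^1$ equal to the tuple of Section \ref{jump-sec}, with $x^2=0$, and with $\bt=(t,t)$ for $t \in [t_-,t_+]$. By part (iii), the function
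\[ \Theta(t) \coloneqq 1 + t^2 \left( k^2 \Phi^*(V+\sqrt t S) - \frac{d}{dt} \psi(t,t) \right) \]
equals $\theta(N_\bt) + O(1/\Lambda)$. For large $\Lambda$, parts (i) and (ii) supply the hypotheses of Corollary \ref{three}. So $\Theta(t_-) > \frac34 > \Theta(t_+)$, and $\Theta$ never takes the value $\frac34$. Hence $\Phi^*(V+\sqrt t S)$ is discontinuous at some point of $[t_-,t_+]$. As this function is monotone, the discontinuity is a jump. The pair $X \coloneqq V + \sqrt{t_-/2}\, S$ has finite free Fisher information and has the same jump at a positive time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Take $s$, $C$ and $t_*$ from Section \ref{cubic-sec}, with $m$ large, and let $\sigma \coloneqq m^{-2}$. Apply Proposition \ref{pack} with $k=m^3$, with $x^1$ equal to $s$ padded with zeros, with $x^2=C$, and with $\bt \in [\sigma,3t_*]^2$. Up to errors $O(1/\Lambda)$, and for an absolute constant $A$, we have
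\begin{align}
 \Err_1(\bt) &\leq m t_1, \label{e1}\\
 \Err_2(\bt) &\leq A m^2 \min(t_1,1), \label{e2}\\
 \Err_2(\bt) &\geq m^2/2 \qquad \text{if } t_1,t_2 \geq t_*. \label{e3}
\end{align}
Indeed, the elements $y_a \coloneqq s_a + \sqrt{t_1} S^1_a$ lie within $O(1/\Lambda)$ of $N_\bt$, which gives \eqref{e1}. The same is then true of $C_\alpha(y)$, and $\|C_\alpha(y) - C_\alpha(s)\| = O(\sqrt{t_1/m})$ when $t_1 \leq 1$. Together with \eqref{variance} this gives \eqref{e2}. Finally, \eqref{e3} follows from Proposition \ref{pack}(ii), \eqref{threshold} and \eqref{variance}.

Suppose, for a contradiction, that every pair $Y=Y(\bt)$ satisfies $\chi^*(Y_1,\lambda Y_2) = \chi^*(Y) + \log\lambda$ for all $\lambda>0$. By \eqref{dilate}, the two coordinates may then be rescaled independently. Let $\bt' = \bt + (d_1,d_2)$ with $d_1,d_2>0$, and apply \eqref{debruijn} to the pair $(d_1^{-1/2} Y_1(\bt), d_2^{-1/2} Y_2(\bt))$. Dividing a coordinate by $\sqrt{d_j}$ multiplies its score by $\sqrt{d_j}$, so we get
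\[ \chi^*(Y(\bt')) - \chi^*(Y(\bt)) = \frac12 \int_{[\bt,\bt']} \sum_{j=1}^2 \|J_j(Y)\|_2^2\, dt_j. \]
Thus, along polygonal paths on which both coordinates strictly increase, this line integral depends only on the endpoints. The same is true of the integral of $d\psi$, and hence of
\[ \omega \coloneqq d\psi - k^2 \sum_{j=1}^2 \|J_j(Y)\|_2^2\, dt_j = \sum_{j=1}^2 \left( \frac{\Err_j(\bt)}{t_j^2} + O(1/\Lambda) \right) dt_j. \]

We compare two such paths from $(\sigma,t_*)$ to $(2t_*,3t_*)$, each with one corner. The first has its corner at $(t_*,2t_*)$. On its second segment \eqref{e3} applies, and $\Err_1,\Err_2 \geq 0$ everywhere, so
\[ \int \omega \geq \frac{m^2}{2} \left( \frac1{2t_*} - \frac1{3t_*} \right) - O(1/\Lambda) = \frac{m^{3/2}}{12 \cdot 10^5} - O(1/\Lambda). \]
The second path has its corner at $(2\sigma, 3t_*-\sigma)$. On its first segment $t_1 \leq 2\sigma$, and on its second segment $t_2$ increases by only $\sigma$. Since $t_2 \geq 1$ throughout, \eqref{e1} and \eqref{e2} give
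\[ \int \omega \leq m \log\frac{2t_*}{\sigma} + 3A m^2 \sigma + O(1/\Lambda). \]
The first two terms are $O(m \log m)$. Choosing first $m$ and then $\Lambda$ large makes the two bounds incompatible. So the scaling rule fails for some $Y(\bt)$, and this pair has finite free Fisher information by \eqref{mmse}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $Y$ and $\lambda$ be the counterexample just found. Replacing $Y_2$ by $\lambda Y_2$ does not change the algebra it generates, and adds $\log\lambda$ to both $\chi^*(Y_2)$ and $\chi(Y)$. Suppose that equality held in (i), or in (ii), for both $(Y_1,Y_2)$ and $(Y_1,\lambda Y_2)$. Subtracting would give the scaling rule, which is false. For the same reason $\chi \neq \chi^*$ for one of these two pairs, and then $\chi<\chi^*$ by \cite{bcg}.

It remains to see that $\chi(Y)>-\infty$. With $t \coloneqq \min(t_1,t_2)$, the pair $Y$ has the law of $V'+\sqrt t S$, where $V'$ lies in a matrix algebra over a free group factor. Take deterministic matrix approximations of $V'$, bounded in norm, and add $\sqrt t$ times a GUE pair. The resulting random matrices converge in law to $Y$ and have normalized classical entropy $\log(2\pi e t)$. By the description of $\chi$ in Jekel's appendix to \cite{st}, $\chi(Y)$ is at least this number.
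\end{proof}

\begin{remark}
Continuity also fails for a single variable relative to a subalgebra. Take $x^1$ as in the proof of Theorem \ref{jump}. Then $B_1+\sqrt t S_1$ and $M_k(\C)$ generate $M_k(\C) \otimes N$, where $N = W^*(G(\beta) : \beta \in H_1)$, and the proof of \eqref{mmse} gives
\[ \Phi^*(B_1+\sqrt t S_1 : M_k(\C)) = \frac1t - \frac{1-\theta(N)}{k^2 t^2}. \]
By Corollary \ref{three} and Proposition \ref{loss}, this function has a jump.
\end{remark}

\appendix

\section{Proof of the cumulant bound}\label{app}

For completeness we prove Proposition \ref{cumulant}, following the method of \cite{openai,jekel}. Put $Y \coloneqq X+S$. Define linear functionals $c_w$ on polynomials, indexed by words $w$ in $\{1,\dots,n\}$, by
\[ c_\emptyset(P) \coloneqq \tau(P(Y)), \qquad c_{wj}(P) \coloneqq (c_w \otimes c_\emptyset)(\partial_j P). \]
For a monomial $P$ and a word $w$ of length $d$, the number $c_w(P)$ is a sum over the occurrences of $w$ as a subsequence of $P$. Each occurrence contributes the product of the traces of the $d+1$ remaining intervals.

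Expand $\tau(zP(Y))$ by the moment-cumulant formula, and group the noncrossing partitions according to the block containing $z$. Mixed cumulants of $Q$ and $S$ vanish, so we obtain the finite sum
\begin{equation}\label{expand}
 \tau(zP(Y)) = \sum_w \kappa(z,X_{w_1},\dots,X_{w_d})\, c_w(P).
\end{equation}

Let $U_w$ be the polynomial in $S$ that corresponds to the vector $e_{w_d} \otimes \dots \otimes e_{w_1}$ of the full Fock space. The $U_w$ are orthonormal. Left multiplication by $S_j$ is creation plus annihilation, and annihilation acts on polynomials in $S$ as $(\tau \otimes \id)\partial_j$. Hence
\[ U_{wj} = S_j U_w - (\tau \otimes \id)(\partial_j U_w). \]
The score of $S_j$ within $(X,S)$ is $S_j$. Writing $\partial_j P = \sum P' \otimes P''$, we therefore have
\[ \tau(S_j U_w P(Y)) = \tau\big( (\tau \otimes \id)(\partial_j U_w)\, P(Y) \big) + \sum \tau(U_w P'(Y))\, \tau(P''(Y)). \]
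By induction on the length of $w$, the last two identities give $c_w(P) = \tau(U_w P(Y))$. Bessel's inequality now yields $\sum_w |c_w(P)|^2 \leq \|P(Y)\|_2^2$. We apply the Cauchy--Schwarz inequality to \eqref{expand} and take the supremum over $P$ with $\|P(Y)\|_2 \leq 1$. Since polynomials in $Y$ are dense in $L^2(N)$, the proposition follows.

\end{document}
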